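\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\so}{\mathrm{SO}(3)}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Cutoff for Kac's master equation]{Total variation cutoff for Kac's master equation with Maxwellian molecules in three dimensions}
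\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the time that Kac's system of $N$ Maxwellian molecules in $\R^3$ needs to reach equilibrium in total variation from the worst initial state. The collisions are isotropic and conserve both momentum and energy. First, we show that a very fast particle can be present until time $(3+2\sqrt2)\log N$, measured in mean free times. Second, we prove that right after this time every solution of the master equation is close to the uniform law. Hence the system has a cutoff. The proof applies a representation by random weights and rotations to the logarithmic gradient of the solution. It combines this with an entropy production inequality whose remainder is governed by a branching random walk.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}
This paper is about the approach to equilibrium in Kac's particle model \cite{Kac} of a spatially homogeneous gas, in its physical, three-dimensional form. The state of the gas is a point of the sphere
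\[
\CS=\Big\{v\in(\R^3)^N:\ \sum_i v_i=0,\ \sum_i|v_i|^2=3N\Big\}.
\]
Each unordered pair $b=\{i,j\}$ of particles collides at rate $1/N$, whatever the velocities are. The outcome of a collision is
\begin{equation}\label{eq:rule}
v_i'=\frac{v_i+v_j}2+\frac{|v_i-v_j|}2\,\sigma,\qquad
v_j'=\frac{v_i+v_j}2-\frac{|v_i-v_j|}2\,\sigma,
\end{equation}
where $\sigma$ is uniformly distributed on the unit sphere of $\R^3$. Write $Q_b$ for the average over the outcome. The law $F_t$ of the state $V_t$ solves the \emph{master equation}
\begin{equation}\label{eq:master}
\partial_tF_t=LF_t,\qquad L=\frac1N\sum_b(Q_b-\mathrm{Id}).
\end{equation}
The semigroup $P_t=e^{tL}$ is symmetric with respect to the uniform probability $\pi$ on $\CS$. The mean-field limit of \eqref{eq:master} is the Boltzmann equation for Maxwellian molecules with constant cross section. We study
\[
d_N(t)=\sup_{x\in\CS}\|P_t(x,\cdot)-\pi\|_{\TV}.
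\]

\subsection*{Notice:}
Several standard properties of the heat semigroup on a sphere are used below. They are stated in Appendix \ref{app}.

\subsection{Related results}
The question of how fast the master equation relaxes goes back to \cite{Kac}. Most of the answers concern Kac's one-dimensional caricature, which does not conserve momentum. We list the results closest to ours.
\begin{itemize}
\item \emph{Spectral gap and entropy in dimension one.}
The gap is bounded below uniformly in $N$ \cite{Janvresse}, and its value is known \cite{CCL}. The best constant in the inequality between entropy and entropy production is essentially of order $1/N$ \cite{Villani03,Einav}.
\item \emph{Total variation in dimension one.}
Pillai and Smith \cite{PS17} proved that the worst-case mixing time is of order $N\log N$ collisions. Smith \cite{Smith} had obtained this order for a related chain on the simplex. Caputo, Quattropani and Sau \cite{CQS} established a Wasserstein cutoff for such exchange models. Recently, Jain and Mizgerd \cite{JM} proved a total variation cutoff for the caricature started from a coordinate vector. They identified its location as given by the speed of a branching random walk.
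\item \emph{The three-dimensional model.}
Carlen, Geronimo and Loss \cite{CGL} computed the spectral gap of \eqref{eq:master}; see also \cite{Caputo}. Mischler and Mouhot \cite{MM} proved relaxation uniformly in $N$ for chaotic data, and Rousset \cite{Rousset} obtained algebraic rates in a Wasserstein distance. The last two results measure the distance \emph{per particle}. None of these results controls $d_N$, and we know of no published bound of order $\log N$ for the mixing time.
\item \emph{Probabilistic representations.}
McKean \cite{McKean} wrote solutions of Kac's equation as randomly weighted sums indexed by trees. Dolera and Regazzini \cite{DR} extended this to $\R^3$. Bassetti, Ladelli and Matthes \cite{BLM} attached a weight and a rotation to each leaf, in every dimension $d\ge3$, in order to study inelastic collisions. They separated the two effects: moments of the weights govern sizes, and averaging over the rotations gives contraction.
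\end{itemize}

\subsection{Results and Method}
Our result is the following; a more precise form is Theorem \ref{thm:main}.
\begin{theorem}\label{thm:simple}
Let $t_*=(3+2\sqrt2)\log N$. For every $\eps\in(0,1)$,
\[
\lim_{N\to\infty}d_N\big((1-\eps)t_*\big)=1,\qquad \lim_{N\to\infty}d_N\big((1+\eps)t_*\big)=0.
\]
\end{theorem}
The constant has a simple origin. A fast particle shares its energy with a slow partner in proportions $U$ and $1-U$, with $U$ uniform. So the fast particles contribute about $N^pe^{-\lambda(p)t}$ to $\sum_i|v_i|^{2p}$, where
\begin{equation}\label{eq:lambda}
\lambda(p)=1-\E[U^p+(1-U)^p]=\frac{p-1}{p+1}.
\end{equation}
The minimum of $p/\lambda(p)$ over $p>1$ is $3+2\sqrt2$. This mechanism is the one found in \cite{JM} for the caricature.

The difficulty is the upper bound. In dimension one the energies $v_i^2$ evolve linearly and autonomously, which gives a coupling with an explicit contraction rate \cite{Hauray,PS17}. Under \eqref{eq:rule} the energies do not form a Markov process, and no coupling with a sharp rate is available.

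We take from \cite{BLM} the tree representation used in Proposition \ref{prop:bulk}. Weights and rotations also appear, with separate roles, in our study of the \emph{score} $S=\nabla\log f$ of the solution $f$, after smoothing by the heat flow on $\CS$. The score is a conditional expectation of a second Kac process, driven by the same rotations. Averaging over the rotations makes its typical coordinates small, at a rate that need not be sharp. The weights control its few large coordinates, at the sharp rate. We then prove a new inequality, Proposition \ref{prop:EP}, of the form
\[
\text{entropy production}\ \ge\ \tfrac9{20}\,\text{entropy}\ -\ \text{a remainder due to large coordinates}.
\]
Since $\frac9{20}$ exceeds the decay rate of the remainder, the entropy decays as fast as the remainder does. A rank argument finally removes the smoothing.

Other ingredients have earlier sources. Integrating entropy production along a heat flow is the method of \cite{TV,Villani03}. The contraction of the score is an infinitesimal form of Tanaka's coupling \cite{Tanaka}, used for the Fisher information in \cite{Villani98}, and its coercivity rests on an identity of the kind used in \cite{Rousset}. The reduction to blocks of particles follows the spirit of \cite{Caputo}. A Malliavin matrix was used for Kac's walk on $\mathrm{SO}(n)$ in \cite{PS26}.

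\subsection{Plan of the paper}
Section \ref{sec:set} contains the main theorem and the representation. Section \ref{sec:weights} studies the weights and proves the lower bound. Section \ref{sec:score} is devoted to the score and to the entropy production inequality. Section \ref{sec:smooth} shows that the smoothing is harmless. The upper bound is assembled in Section \ref{sec:proof}.

\section{The master equation as a random product of rotations}\label{sec:set}

\subsection{Notations}
Throughout, $N$ is large. The constants $c,C>0$ may change from line to line. They may depend on fixed parameters such as $\eps$, but never on $N$, on the time, on the initial state or on the smoothing parameter $\tau$.

We identify measures on $\CS$ with their densities with respect to $\pi$, and we set
\[
H(f)=\int f\log f\dd\pi,\qquad I(f)=\int f\,|\nabla\log f|^2\dd\pi .
\]
Gradients on $\CS$ are regarded as vectors of $(\R^3)^N$. Thus a tangent vector $z$ at $v$ has components $z_i\in\R^3$, with $\sum_iz_i=0$ and $\sum_iv_i\cdot z_i=0$. The heat semigroup of $\CS$ is $K_\tau=e^{\tau\Delta}$. The standard Gaussian on $\R^3$ is $\CM$, and $\mu_t=N^{-1}\sum_i\delta_{V_{t,i}}$ is the empirical measure. We fix
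\[
t_0=2.6\log N,\qquad t_1=2.7\log N,\qquad t_2=5.8\log N<t_*,\qquad \tau_0=\exp(-\log^5N).
\]
Finally, $p_*=1+\sqrt2$ is the point where $\lambda(p)/p$ is maximal. We have $\lambda(p_*)=\sqrt2-1$, and
\[
\gamma:=\lambda(p_*)/p_*=3-2\sqrt2,\qquad t_*=\gamma^{-1}\log N .
\]

\subsection{Main results}
\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$.
\begin{itemize}
\item[(i)] There is $c>0$ such that $d_N((1+\eps)t_*)\le N^{-c}$ for all large $N$.
\item[(ii)] If $x=x^N\in\CS$ satisfies $\max_i|x_i|^2\ge N$, then $\|P_{(1-\eps)t_*}(x,\cdot)-\pi\|_\TV\to1$.
\end{itemize}
\end{theorem}
States as in (ii) exist: give opposite velocities to two particles and leave the others at rest. So Theorem \ref{thm:simple} follows.

The proof of (i) uses the exact spectral gap. We quote it in the normalization of \cite[Section 2.3]{Caputo}.
\begin{proposition}[see \cite{CGL}]\label{prop:gap}
Consider $m\ge3$ particles, with the uniform law on a nondegenerate sphere of given total momentum and energy. For every square integrable $u$,
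\[
\frac1m\sum_b\langle u,(\mathrm{Id}-Q_b)u\rangle\ge\frac13\Var(u).
\]
\end{proposition}
\begin{remark}
Isotropy of the scattering law is used in Propositions \ref{prop:gap} and \ref{prop:rep}, among other places. We make no claim for other cross sections, or about the width of the cutoff window.
\end{remark}

\subsection{A probabilistic representation}
For $b=\{i,j\}$ and $O\in\so$, let $R_{b,O}$ be the linear isometry of $(\R^3)^N$ that replaces $z_i-z_j$ by $O(z_i-z_j)$ and preserves $z_i+z_j$ and all other components. Then $Q_bf=\int f\circ R_{b,O}\dd O$, where $\mathrm{d}O$ is the Haar probability. Attach an independent Haar rotation $O_k$ to the $k$th collision, whose pair is $b_k$. If there are $n$ collisions before time $t$, put
\[
R_t=R_{b_n,O_n}\cdots R_{b_1,O_1}.
\]
\begin{proposition}\label{prop:rep}
For each $z\in(\R^3)^N$, the process $R_tz$ follows the dynamics \eqref{eq:rule}. Moreover $K_\tau P_t=P_tK_\tau$. If $V_0$ has a smooth positive density $f$ and $V_t=R_tV_0$, then
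\begin{equation}\label{eq:score}
\nabla\log P_tf\,(V_t)=\E\big[R_t\nabla\log f(V_0)\,\big|\,V_t\big].
\end{equation}
\end{proposition}
\begin{proof}
A Haar rotation sends a given unit vector to a uniform one, which proves the first claim. We have $P_tf=\E[f\circ R_t^{-1}]$, and $K_\tau$ commutes with isometries. Differentiation gives $\nabla P_tf(v)=\E[R_t\nabla f(R_t^{-1}v)]$. This is \eqref{eq:score}, since $(R_t,V_t)$ has density $f(R^{-1}v)$ with respect to $\mathrm{Law}(R_t)\otimes\pi$.
\end{proof}

The weights enter as follows. In \eqref{eq:rule}, let $e$ be the direction of $v_i-v_j$, chosen arbitrarily if $v_i=v_j$. Then $U=(1+\sigma\cdot e)/2$ is uniform on $[0,1]$ and independent of the past. We have $|v_i'-v_j|=\sqrt U|v_i-v_j|$ and $|v_j'-v_j|=\sqrt{1-U}|v_i-v_j|$. Hence
\begin{equation}\label{eq:split}
\big||v_i'|-\sqrt U|v_i|\big|\le2|v_j|,\qquad \big||v_j'|-\sqrt{1-U}|v_i|\big|\le2|v_j|.
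\end{equation}
The associated \emph{branching random walk} starts from one unit mass. Each mass splits at rate one into the fractions $U$ and $1-U$. The sum of the $p$th powers of the masses at time $t$ has mean $e^{-\lambda(p)t}$.

\section{Fast particles and the branching random walk}\label{sec:weights}

\subsection{Decay of large coordinates}
For $1<p\le k$ define
\[
\Phi(y)=\Phi_{p,k}(y)=\int_0^y\min(u^{p-1},u^{k-1})\dd u .
\]
This function is convex and increasing, and
\begin{equation}\label{eq:Phi}
\Phi(ay)\le\max(a^p,a^k)\Phi(y),\qquad \Phi(y)\le\min(y^p,y^k),\qquad \Phi(y)\ge y^p/k\ \text{ for }y\ge1.
\end{equation}
\begin{lemma}\label{lem:tail}
Let $0<\eps<\lambda(p)$. For $z\in(\R^3)^N$ and $\theta=|z|^2/N$,
\[
\E\sum_i\Phi\big(|(R_tz)_i|^2\big)\le e^{-(\lambda(p)-\eps)t}\sum_i\Phi(|z_i|^2)+CN\Phi(\theta).
\]
In particular, for every initial law on $\CS$,
\begin{equation}\label{eq:mom}
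\E\sum_i|V_{t,i}|^{2p}\le(3N)^pe^{-(\lambda(p)-\eps)t}+CN.
\end{equation}
\end{lemma}
\begin{proof}
Write $\Phi_i=\Phi(|z_i|^2)$, and consider a pair with $|z_j|\le|z_i|$. Suppose first that $|z_j|\le\eta|z_i|$, where $\eta>0$ is a small constant. By \eqref{eq:lambda}, \eqref{eq:split} and \eqref{eq:Phi}, the expected change of $\Phi_i+\Phi_j$ in a collision is at most $-(\lambda(p)-\eps/2)\Phi_i$. For any other pair the change is at most $2^{k+1}\Phi_i$, by conservation of energy.

The fraction of indices $j$ with $|z_j|>\eta|z_i|$ is at most $\rho_i=\min(1,\theta/(\eta|z_i|)^2)$. Therefore
\[
L\sum_i\Phi_i\le\sum_i\Phi_i\big[-(\lambda(p)-\eps/2)(1-\rho_i)+2^{k+1}\rho_i\big].
\]
The bracket is at most $-(\lambda(p)-\eps)$ when $|z_i|^2\ge C\theta$. For the remaining indices, $\Phi_i\le C\Phi(\theta)$. Since $\theta$ is conserved, Gronwall's lemma gives the first claim. The choice $k=p$ gives \eqref{eq:mom}.
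\end{proof}

\subsection{Convergence of the empirical measure}
\begin{proposition}\label{prop:bulk}
There is $c>0$ with the following property. For every weak neighbourhood $\CU$ of $\CM$, every initial law on $\CS$ and every $t\ge t_0$, we have $\PP(\mu_t\notin\CU)\le C_\CU N^{-c}$.
\end{proposition}
\begin{proof}
Put $T=0.05\log N$ and $s=t-T\ge2.55\log N$. Since $\lambda(3/2)=1/5$, \eqref{eq:mom} gives $\E\int|v|^3\dd\mu_s\le C$.

Let $\Theta_u=\int v\otimes v\dd\mu_u$. A direct computation gives $L\Theta=-\frac12(\Theta-\mathrm{Id})$. The quadratic variation of $\Theta$ grows at rate at most $CN^{-2}\sum_i|v_i|^4$. By \eqref{eq:mom} with $p=2$,
\[
\frac{\mathrm d}{\mathrm du}\E\|\Theta_u-\mathrm{Id}\|^2\le-\E\|\Theta_u-\mathrm{Id}\|^2+Ce^{-u/4}+C/N .
\]
Hence $\E\|\Theta_s-\mathrm{Id}\|\le CN^{-c}$.

Put $\xi^\pm=(\xi\pm|\xi|\sigma)/2$. By Bobylev's identity \cite{Bobylev}, the characteristic function of the empirical measure satisfies
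\[
L\hat\mu(\xi)=\E_\sigma[\hat\mu(\xi^+)\hat\mu(\xi^-)]-\hat\mu(\xi).
\]
Its martingale part has variance at most $8T/N$ on $[s,t]$. Let $\varphi_u$ solve $\partial_u\varphi(\xi)=\E_\sigma[\varphi(\xi^+)\varphi(\xi^-)]-\varphi(\xi)$ with $\varphi_0=\hat\mu_s$. Gronwall's lemma, applied to $\sup_\xi\E|\hat\mu_{s+u}(\xi)-\varphi_u(\xi)|$, yields
\[
\E|\hat\mu_t(\xi)-\varphi_T(\xi)|\le\sqrt{8T/N}\,e^{3T}\le N^{-1/4}.
\]

Now let each frequency $\xi$ split at rate one into $\xi^+$ and $\xi^-$, and let $\xi_l$ be the frequencies present at time $T$. Conditioning on the first split shows that $\varphi_T(\xi)$ is the mean of $\prod_l\hat\mu_s(\xi_l)$ over the tree; this is the representation of \cite{DR,BLM}. The numbers $|\xi_l|^2/|\xi|^2$ are the masses of the branching random walk. So $\sum_l|\xi_l|^2=|\xi|^2$ and $\E\sum_l|\xi_l|^3=e^{-T/5}|\xi|^3$. Comparing each factor with $e^{-|\xi_l|^2/2}$ by Taylor's formula, we find
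\[
|\varphi_T(\xi)-e^{-|\xi|^2/2}|\le\|\Theta_s-\mathrm{Id}\|\,|\xi|^2+C\Big(1+\int|v|^3\dd\mu_s\Big)e^{-T/5}|\xi|^3 .
\]
Thus $\E|\hat\mu_t(\xi)-\hat\CM(\xi)|\le CN^{-c}(1+|\xi|^3)$. It follows that $\E|\mu_t(\phi)-\CM(\phi)|\le C_\phi N^{-c}$ for every $\phi\in C_c^\infty(\R^3)$. The set $\CU$ contains a neighbourhood defined by finitely many such $\phi$, and Markov's inequality concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}
Let $Z_T$ be the largest mass of the branching random walk at an integer time $T$. By the Hammersley--Kingman--Biggins theorem \cite{Biggins},
\[
T^{-1}\log Z_T\longrightarrow-\sup_{p>0}\lambda(p)/p=-\gamma\qquad\text{almost surely}.
\]
The convergence also holds in $L^1$, because $1/Z_T$ is at most the number of masses, whose mean is $e^T$. Fix $T$ with $\E\log Z_T\ge-(1+\eps/2)\gamma T$, and let $\ell=\lceil(1-\eps)t_*/T\rceil$.

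Mark a particle with $|x_i|^2\ge N$ and give it mass one. When a marked particle hits an unmarked one, mark both, and share the mass in the proportions $U$ and $1-U$ of \eqref{eq:split}. At the times $T,2T,\dots,\ell T$, keep only the mark with the largest mass.

While $n$ particles are marked, each of them splits at rate $1-n/N$, and two marked particles collide at total rate at most $n^2/N$. So, outside an event of probability $O(N^{-1}\log N)$, the masses can be coupled with $\ell$ independent runs of the branching random walk. By the law of large numbers, the final mass exceeds $N^{-1+\eps/3}$ with probability tending to one.

Since $N^{-1}\sum_j|v_j|\le\sqrt3$, the sum of the speeds of all the unmarked partners has mean $O(\log N)$. Iterating \eqref{eq:split}, we see that with probability tending to one some particle has speed at least $N^{\eps/6}-\log^2N$ at time $\ell T$. Under $\pi$, all speeds are below $\log N$ with probability tending to one. The distance to $\pi$ is non-increasing in time, so the claim follows.\qed

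\section{Study of an instrumental process: the score}\label{sec:score}

\subsection{Basic properties of the score}
Let $h_\tau(x,y)$ be the heat kernel of $\CS$.
\begin{lemma}\label{lem:heat}
Let $X$ have law $F$ on $\CS$. Given $X$, let $V$ have density $h_\tau(X,\cdot)$, and put $\delta=\nabla_y\log h_\tau(X,V)$. Then $\nabla\log K_\tau F(V)=\E[\delta|V]$. For fixed $q\ge1$ and $r\ge0$,
\[
\E\big(\tau|\delta|^2\big)^q\le CN^q,\qquad
\E\sum_i(1+|V_i|)^r\big(\tau|\delta_i|^2\big)^q\le C\Big(N+\E\sum_i|X_i|^{2q+r}\Big).
\]
Also $\E\sum_i|V_i|^{2q}\le C(N+\E\sum_i|X_i|^{2q})$.
\end{lemma}
\begin{proof}
The first identity follows by differentiating under the integral. The bound on $|\delta|$ is (K4) of the Appendix.

Write $V=X\cos\vartheta+\omega\sin\vartheta$, with $\omega\in\CS$ orthogonal to $X$. Given $X$, the vector $\omega$ is uniform on the equator, so all moments of $|\omega_i|$ are bounded. The angle $\vartheta$ is independent of $(X,\omega)$. The kernel depends only on $\vartheta$. Hence $|\delta|$ is a function of $\vartheta$, and $\delta$ is parallel to $\omega\cos\vartheta-X\sin\vartheta$. Therefore
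\[
|V_i|\le|X_i|+|\omega_i|,\qquad |\delta_i|\le\frac{|\delta|}{\sqrt{3N}}\big(|X_i|+|\omega_i|\big),
\]
and the remaining bounds follow by independence.
\end{proof}

\subsection{Contraction by averaging over the rotations}
The next result gains a small power of $N$ over the trivial size of the entropy.
\begin{proposition}\label{prop:first}
There is $c_0>0$ such that $H(K_{\tau_0}F_{t_1})\le N^{1-2c_0}$ for every initial state.
\end{proposition}
\begin{proof}
Fix $\tau\in[\tau_0,6]$, and take $(V,\delta)$ from Lemma \ref{lem:heat} with $F=F_{t_0}$. Restart the clock and put $V_s=R_sV$, which has law $K_\tau F_{t_0+s}$. Let $\delta_s$ be the conditional expectation of $R_s\delta$ given $(V,\delta)$, the times and pairs of the collisions, and the whole path of $V_s$. By \eqref{eq:score} and Jensen's inequality,
\[
I(K_\tau F_{t_0+s})\le\E|\delta_s|^2 .
\]

Under this conditioning the rotations $O_k$ are independent. Each is uniform among the rotations that send the incoming direction $e$ to the outgoing direction $\sigma$, so its mean is $\sigma\otimes e$. Thus $(V_s,\delta_s)$ is a Markov process. At a collision, $\delta_i+\delta_j$ is preserved, and $\delta_i-\delta_j$ is replaced by $(e\cdot(\delta_i-\delta_j))\sigma$. The vector $\delta_s$ stays tangent to $\CS$ at $V_s$. If $\CL$ denotes the generator, then
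\begin{equation}\label{eq:loss}
\CL|\delta|^2=-\frac1{2N}\sum_{i<j}\frac{|(v_i-v_j)\times(\delta_i-\delta_j)|^2}{|v_i-v_j|^2}\le0 .
\end{equation}

Put $A=\sum_i|v_i||\delta_i|^2$. A collision does not increase $|\delta_i|^2+|\delta_j|^2$. By \eqref{eq:split}, $\E\max(|v_i'|,|v_j'|)\le\frac78|v_i|+2|v_j|$, and the same holds with $i$ and $j$ exchanged. Hence
\begin{equation}\label{eq:A}
\CL A\le-\tfrac19A+4|\delta|^2 .
\end{equation}

We now bound \eqref{eq:loss} from above. Let $M$ be a large constant, let $\CN=\{i:|v_i|\le M\}$, and let $\langle\cdot\rangle$ denote the average over $\CN$. Set
\[
\bar v=v-\langle v\rangle,\quad \bar\delta=\delta-\langle\delta\rangle,\quad \Theta=\langle\bar v\otimes\bar v\rangle,\quad G=\langle\bar v\otimes\bar\delta\rangle .
\]
If the empirical measure lies in a suitable neighbourhood $\CU$ of $\CM$, depending on $M$, then $|\CN|\ge N/2$, $|\langle v\rangle|\le1$ and $\tr\Theta-\|\Theta\|_{\rm op}\ge1$. Expanding the squares, we then get
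\begin{align*}
\frac1{|\CN|^2}\sum_{i,j\in\CN}|(v_i-v_j)\times(\delta_i-\delta_j)|^2
&=2\langle|\bar v\times\bar\delta|^2\rangle+2\big\langle|\bar\delta|^2\tr\Theta-\bar\delta\cdot\Theta\bar\delta\big\rangle\\
&\qquad+4\tr(GG^T)-2\tr(G^2)-2(\tr G)^2\\
&\ge2\langle|\bar\delta|^2\rangle-2(\tr G)^2 .
\end{align*}
Since $\delta$ is tangent, both $|\sum_{\CN}\delta_i|$ and $|\sum_{\CN}v_i\cdot\delta_i|$ are at most
\[
\sum_{i\notin\CN}|v_i||\delta_i|\le(3NA/M)^{1/2}.
\]
Also $\sum_{i\notin\CN}|\delta_i|^2\le A/M$, and $|v_i-v_j|\le2M$ on $\CN$. So, with an absolute constant $C_1$,
\[
\CL|\delta|^2\le-\frac1{16M^2}\Big(|\delta|^2-\frac{C_1}MA\Big)\qquad\text{when the empirical measure is in }\CU .
\]

Fix $M\ge144C_1$ and put $W=|\delta|^2+A/(128M^2)$. Together with \eqref{eq:loss} and \eqref{eq:A}, the last inequality gives
\[
\CL W\le-cW+C|\delta|^2\one\{\mu\notin\CU\}.
\]
By Lemma \ref{lem:heat} and \eqref{eq:mom} with $p=3/2$, we have $\E W_0\le CN/\tau$. Next, $|\delta_s|\le|\delta_0|$, and $K_\tau F_{t_0+s}$ is the law at time $t_0+s$ of the process started from $K_\tau F_0$. So Proposition \ref{prop:bulk} and the Cauchy--Schwarz inequality bound the mean of the last term by $CN^{1-c}/\tau$.

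At $s=t_1-t_0$, Gronwall's lemma gives $I(K_\tau F_{t_1})\le CN^{1-c}/\tau$. Integrate over $\tau\in[\tau_0,\tau_0+5]$ and use (K1). Since $\log(1/\tau_0)=\log^5N$, the claim follows.
\end{proof}

\subsection{Entropy production on blocks}
For a smooth positive $f$, define
\[
D(f)=\frac1N\sum_b\iint f\log\frac f{f\circ R_{b,O}}\dd\pi\dd O,\qquad
J(f)=\frac1N\sum_b\iint f\,\Big|\nabla\log\frac f{f\circ R_{b,O}}\Big|^2\dd\pi\dd O .
\]
The heat flow commutes with composition by $R_{b,O}$. Using (K2) for the second identity, we have
\begin{equation}\label{eq:DJ}
\frac{\mathrm d}{\mathrm dt}H(P_tf)=-D(P_tf),\qquad \frac{\mathrm d}{\mathrm d\tau}D(K_\tau f)=-J(K_\tau f).
\end{equation}

Let $B$ be a set of $m\ge3$ particles. A \emph{$B$-fibre} is a subset of $\CS$ on which the velocities outside $B$ are prescribed. Almost every fibre is a round sphere, and $\pi$ conditioned on a fibre is uniform. On a given fibre, define $I_B$, $D_B$ and $J_B$ like $I$, $D$ and $J$, with three changes: use the uniform law of the fibre, the gradient $\nabla_B$ along it, and $\frac1m\sum_{b\subset B}$ in place of $\frac1N\sum_b$.

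\begin{lemma}\label{lem:block}
Suppose that $|\nabla_B\log f|^2\le a+W$ on a fibre, where $a\ge0$ is a constant and $W\ge0$ is a function. Then, with an absolute constant $C$,
\[
I_B(f)\le2J_B(f)+Cm\Big(aD_B(f)+\int fW\Big).
\]
\end{lemma}
\begin{proof}
All integrals are over the fibre. By homogeneity we may assume $\int f=1$. Let $\eta=1/10$ and $G=\{|\log f|<\eta\}$. Let $u$ be $\log f$ truncated at the levels $\pm\eta$, so that $\nabla_Bu=\one_G\nabla_B\log f$ almost everywhere.

The Laplacian $\Delta_B$ of the fibre commutes with each $R=R_{b,O}$, $b\subset B$. Proposition \ref{prop:gap}, applied to the centred function $(-\Delta_B)^{1/2}u$, therefore gives
\[
\frac23\int_G|\nabla_B\log f|^2\le\frac1m\sum_{b\subset B}\iint|\nabla_Bu-\nabla_B(u\circ R)|^2\dd O .
\]
If both $v$ and $Rv$ are in $G$, the integrand on the right is at most $e^\eta f|\nabla_B\log(f/f\circ R)|^2$. If exactly one of them is in $G$, it is at most the value of $a+W$ at that point. Otherwise it vanishes. So the right-hand side is at most
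\[
e^\eta J_B+m\Big(a\int_{G^c}1+e^\eta\int fW\Big).
\]
Moreover,
\[
I_B\le e^\eta\int_G|\nabla_B\log f|^2+a\int_{G^c}f+\int fW .
\]
Since $\frac32e^{2\eta}<2$, it remains to show that $\int_{G^c}(1+f)\le CD_B$. We have
\[
\int_{G^c}(1+f)\le C\int(\sqrt f-1)^2\le2C\Var(\sqrt f).
\]
By Proposition \ref{prop:gap} and the inequality $\int(\sqrt f-\sqrt g)^2\le\int f\log(f/g)$ for probability densities, $\Var(\sqrt f)\le\frac32D_B$.
\end{proof}

\subsection{An entropy production inequality}
Fix $\eps\in(0,1/2)$ and $k\ge p_*$. Set $m=\lceil N^\eps\rceil$ and $\Phi=\Phi_{p_*,k}$. For a probability density $g$, write $S^\tau=\nabla\log K_\tau g$ and
\[
\CR_\tau(g)=\int\sum_i\Big[\Phi\big(|v_i|^2/\sqrt m\big)+\Phi\big(m^3\tau|S^\tau_i|^2\big)\Big]K_\tau g\dd\pi .
\]
\begin{proposition}\label{prop:EP}
For all large $N$, every probability density $g\le\exp(N^{1-c_0})$ satisfies
\[
D(K_{\tau_0}g)\ge\frac9{20}H(K_{\tau_0}g)-m^2\Big(N^{-10}+\sup_{\tau_0\le\tau\le6}\CR_\tau(g)\Big).
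\]
\end{proposition}
\begin{proof}
Fix $\tau\in[\tau_0,6]$, and write $f=K_\tau g$ and $S=S^\tau$. Let $\avg$ denote the average over all sets $B$ of size $m$.

Apply Lemma \ref{lem:block} with
\[
a=m^{-2}/\tau,\qquad W=\sum_{i\in B}|S_i|^2\,\one\{m^3\tau|S_i|^2>1\}.
\]
Integrate over the fibres, average over $B$ and multiply by $N/m$. A given particle lies in $B$ with probability $m/N$, and a given pair with probability at most $m^2/N^2$. Also, $\nabla_B$ is an orthogonal projection of $\nabla$. Using \eqref{eq:Phi}, we obtain
\begin{equation}\label{eq:avg}
\int\frac Nm\avg|\nabla_B\log f|^2f\dd\pi\le2J(f)+\frac C{m\tau}D(f)+\frac{Cm}\tau\CR_\tau(g).
\end{equation}

We next compare the left-hand side with $I(f)$. Call $v$ \emph{spread} if each of the unit balls centred at $(0,0,\pm2)$ contains at least $c_1N$ particles. The measure $\pi$ is the law of $N$ independent Gaussian vectors after centring and normalization. So for a small constant $c_1$, Cram\'er's theorem shows that $v$ is spread outside a set of $\pi$-measure $e^{-cN}$. Since $f\le\exp(N^{1-c_0})$, this set has $f$-measure at most $e^{-cN/2}$. By Lemma \ref{lem:heat} and the Cauchy--Schwarz inequality, it contributes at most $N^{-10}/\tau$ to $I(f)$.

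Let $v$ be spread. By Hoeffding's inequality, all but a fraction $2e^{-cm}$ of the sets $B$ contain at least $c_1m/2$ particles from each ball. For these sets,
\[
\sum_{i\in B}|\alpha v_i+\beta|^2\ge cm(\alpha^2+|\beta|^2)\qquad\text{for all }\alpha\in\R,\ \beta\in\R^3 .
\]
The vectors $(\alpha v_i+\beta)_{i\in B}$ form the normal space of the fibre in $(\R^3)^B$. Hence
\[
|\nabla_B\log f|^2\ge\sum_{i\in B}|S_i|^2-\frac Cm\Big(\Big|\sum_{i\in B}S_i\Big|^2+\Big(\sum_{i\in B}v_i\cdot S_i\Big)^2\Big).
\]
If $\sum_{i=1}^Na_i=0$, then $\avg|\sum_{i\in B}a_i|^2\le\frac mN\sum_i|a_i|^2$. This applies to $a_i=S_i$ and to $a_i=v_i\cdot S_i$, because $S$ is tangent. Therefore
\begin{align*}
\frac Nm\avg|\nabla_B\log f|^2&\ge(1-2Ne^{-cm})|S|^2-\frac Cm\sum_i(1+|v_i|^2)|S_i|^2\\
&\ge(1-o(1))|S|^2-\sum_{i:\,|v_i|^2>\sqrt m}|v_i|^2|S_i|^2 .
\end{align*}
In the last sum,
\[
\tau|v_i|^2|S_i|^2\le|v_i|^4+(\tau|S_i|^2)^2\,\one\{\tau|S_i|^2>1\}.
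\]
Since $p_*>2$, \eqref{eq:Phi} shows that the $f$-mean of that sum is at most $Cm\CR_\tau(g)/\tau$. Combining this with \eqref{eq:avg}, we get
\[
(1-o(1))I(K_\tau g)\le2J(K_\tau g)+\frac C{m\tau}D(K_\tau g)+\frac{Cm}\tau\big(\CR_\tau(g)+N^{-10}\big).
\]

Integrate over $\tau\in[\tau_0,\tau_0+5]$. By (K1), the integral of $I$ is at least $(1-e^{-5})H(K_{\tau_0}g)$. By \eqref{eq:DJ}, the integral of $J$ is at most $D(K_{\tau_0}g)$, and $D(K_\tau g)\le D(K_{\tau_0}g)$. Finally $\int\mathrm d\tau/\tau\le2\log^5N=o(m)$. The claim follows, since $(1-e^{-5})/2>9/20$.
\end{proof}

\section{Removal of the smoothing}\label{sec:smooth}
The law $F_t$ has a singular part at all times. This section shows that it is nevertheless almost unchanged by a very small amount of smoothing.
\begin{proposition}\label{prop:desm}
For every initial state and every $t\ge t_2$, we have $\|K_{2\tau_0}F_t-F_t\|_\TV\le N^{-c}$.
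\end{proposition}
The idea is to regard the rotations $O_k$ as parameters, and to show that varying them moves $V_{t_2}$ in every direction.

\subsection{A geometric lemma}
Set $\eta=1/200$, $w=\eta/2$ and $\kappa=0.32<(1-7\eta)/3$. Call $v\in\CS$ \emph{generic} if no line has more than $\eta N$ particles within distance $w$ of it. This holds whenever the empirical measure is within Prokhorov distance $w$ of $\CM$. Put
\[
q_{ij}(z)=|(v_i-v_j)\times(z_i-z_j)|.
\]
A pair $\{i,j\}$ \emph{sees} a subspace $\CK$ of the tangent space at $v$ if $q_{ij}(z)\ge N^{-3}$ for some unit vector $z\in\CK$.

\begin{lemma}\label{lem:see}
If $v$ is generic, at least $\min(\eta^2N^2/2,\ \kappa N\dim\CK)$ pairs see $\CK$.
\end{lemma}
\begin{proof}
We use the following consequence of the Jacobi identity and the triple product formula:
\begin{equation}\label{eq:cross}
|y|\le C\sqrt N\big(|a\times y|+|a'\times y|\big)\quad\text{if }|a|,|a'|\le4\sqrt N\text{ and }|a\times a'|\ge w^2 .
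\end{equation}

Consider the graph of the pairs that see $\CK$, and suppose that it has fewer than $\eta^2N^2/2$ edges. Then fewer than $\eta N$ vertices have degree above $\eta N$. Let $\CH$ be the set of vertices of degree at least $(1-6\eta)N$. At least $(1-7\eta)N|\CH|$ edges join $\CH$ to its complement. So it suffices to prove that $3|\CH|\ge\dim\CK$. If this fails, some unit vector $z\in\CK$ vanishes on $\CH$.

Choose non-adjacent vertices $j_1,j_2$ of degree at most $\eta N$, with $|v_{j_1}-v_{j_2}|\ge w$. Choose $\alpha$ and $\beta$ so that $z_i'=z_i-\alpha v_i-\beta$ satisfies $z'_{j_1}=0$ and $z'_{j_2}\perp v_{j_2}-v_{j_1}$. For non-adjacent $i,j$ we have $q_{ij}(z')=q_{ij}(z)<N^{-3}$. In particular $|z_{j_2}'|\le CN^{-3}$.

Call $j$ \emph{regular} if it is adjacent to neither $j_1$ nor $j_2$, and $v_j$ is at distance more than $w$ from the line through $v_{j_1}$ and $v_{j_2}$. At most $3\eta N$ vertices are not regular. For regular $j$, \eqref{eq:cross} with $a=v_j-v_{j_1}$ and $a'=v_j-v_{j_2}$ gives $|z_j'|\le CN^{-2}$.

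Now let $i\notin\CH$. It has more than $\eta N$ regular non-neighbours $j$, and each satisfies $|(v_i-v_j)\times z_i'|\le CN^{-3/2}$. Since $v$ is generic, three of them form a triangle with two sides $a,a'$ such that $|a\times a'|\ge w^2$. Taking differences and using \eqref{eq:cross}, we get $|z_i'|\le C/N$. As $z$ is tangent and vanishes on $\CH$,
\[
1=z\cdot z=z\cdot z'=\sum_{i\notin\CH}z_i\cdot z_i'\le CN^{-1/2}.
\]
This is a contradiction.
\end{proof}

\subsection{Nondegeneracy of the Malliavin matrix}
Consider a collision of $\{i,j\}$ after time $t_0$, with rotation $O$. Replacing $O$ by $O\exp(a\times\cdot)$ amounts, to first order in $a\in\R^3$, to displacing the incoming state by a tangent vector $y_a$. Its only nonzero components are $\pm\frac12a\times(v_i-v_j)$, at $i$ and $j$. We have
\[
\sum_{\nu=1}^3(y_{e_\nu}\cdot z)^2=\tfrac14q_{ij}(z)^2 .
\]
Use the isometries $R_s$ to identify all tangent spaces along the path with the one at time $t_0$. Let $\Sigma_s$ be the sum of $\sum_\nu y_{e_\nu}\otimes y_{e_\nu}$ over the collisions in $[t_0,s]$.

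\begin{lemma}\label{lem:mall}
With probability at least $1-N^{-c}$, all eigenvalues of $\Sigma_{t_2}$ on the tangent space are at least $\rho:=\exp(-\log^4N)$.
\end{lemma}
\begin{proof}
Put $T=\log\log N$, $\ell=\lfloor(t_2-t_0)/T\rfloor$ and $\varsigma=\exp(-\log^2N)$. Let $n_l$ be the number of eigenvalues of $\Sigma_{t_0+lT}$ below $\varsigma^{3l}$, and let $\CK_l$ be the span of the corresponding eigenvectors. Since $\varsigma^{3\ell}\ge\rho$, it is enough to show that $n_\ell=0$.

During the round $[t_0+lT,t_0+(l+1)T]$, we shrink a subspace $\CK$, starting from $\CK_l$. Whenever the colliding pair sees $\CK$, choose a unit vector $a$ such that the projection of $y=y_a$ on $\CK$ has norm at least $N^{-3}/2$. Then replace $\CK$ by $\CK\cap y^\perp$. Let $y_1,\dots,y_r$ be the vectors chosen in this round. The final dimension is $n_l'=n_l-r$. We claim that
\begin{equation}\label{eq:round}
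n_{l+1}\le n_l'+6e^{-T}n_l .
\end{equation}

Let $Y$ be the map $z\mapsto(y_h\cdot z)_{h\le r}$, so that $\|Y\|\le N^2$. By Gram--Schmidt, the product of the $r$ singular values of $Y|_{\CK_l}$ is at least $N^{-4r}$. So at most $6r/\log N=6re^{-T}$ of them are below $\varsigma$. Hence $|Yz|\ge\varsigma|z|$ on a subspace $\CK'\subset\CK_l$ of dimension at least $r-6re^{-T}$. For $z=z'+z''\in\CK'\oplus\CK_l^\perp$,
\[
z\cdot\Sigma_{t_0+(l+1)T}\,z\ge\varsigma^{3l}|z''|^2+\big(\varsigma|z'|-N^2|z''|\big)_+^2\ge\varsigma^{3(l+1)}|z|^2 .
\]
For the last step, distinguish whether $|z''|$ exceeds $\varsigma|z|/(4N^2)$ or not. The min-max principle now gives \eqref{eq:round}.

By Lemma \ref{lem:see}, while the state is generic, $n=\dim\CK$ drops by one at rate at least $\min(\eta^2N/2,\kappa n)$. The function $\phi(n)=n\exp(4n/(\eta^2N))$ satisfies $n\le\phi(n)\le Cn$ for $n\le3N$, and
\[
\phi(n)-\phi(n-1)\ge\phi(n)\max\Big(\frac1n,\frac2{\eta^2N}\Big).
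\]
So the drift of $\phi(n)$ is at most $-\kappa\phi(n)$ at generic states, and it is never positive. Let $\beta_l$ be the time spent in non-generic states during the round. Given the past at the start of the round, the mean of $n_l'e^{-\kappa\beta_l}$ is at most $Ce^{-\kappa T}n_l$. With $\beta=\sum_l\beta_l$, iteration of \eqref{eq:round} gives
\[
\E\big[n_\ell e^{-\kappa\beta}\big]\le3N\big(Ce^{-\kappa T}\big)^\ell=N^{1-3.2\kappa+o(1)}.
\]
Here $3.2\kappa=1.024>1$. By Proposition \ref{prop:bulk}, $\PP(\beta>1)\le CN^{-c}\log N$. Since $n_\ell$ is an integer, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:desm}}
Since $K_\tau$ commutes with $P_t$, we may take $t=t_2$. Condition on $V_{t_0}$ and on the times and pairs of the collisions in $[t_0,t_2]$. Outside an event of probability $O(N^{-1}\log N)$, their number $n$ is at most $N^2$. Then $V_{t_2}=\Psi(O_1,\dots,O_n)$, for a smooth map $\Psi:\so^n\to\CS$.

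Let $Y_\alpha$, $1\le\alpha\le3n$, be the left-invariant vector fields generated by $e_\nu\times\cdot$ on the factors. They preserve the Haar measure, and both $Y_\alpha\Psi$ and $Y_{\alpha'}Y_\alpha\Psi$ are bounded by $\sqrt{3N}$. On the space $E=\{z:\sum_iz_i=0\}$, define
\[
\Sigma=\Psi\otimes\Psi+\sum_\alpha Y_\alpha\Psi\otimes Y_\alpha\Psi .
\]
The vector $\Psi$ is an eigenvector of $\Sigma$. On the tangent space, $\Sigma$ is isometrically conjugate to $\Sigma_{t_2}$.

Take a smooth $\psi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\psi(\rho\tr\Sigma^{-1}/(3N))$, with $\chi=0$ where $\Sigma$ is singular or $n>N^2$. This function is smooth in the rotations. It equals one if $n\le N^2$ and $\Sigma\ge\rho$, and $\|\Sigma^{-1}\|\le6N/\rho$ on its support. Define $\nu(\cdot)=\E[\chi\,\one\{V_{t_2}\in\cdot\}]$. Then $\nu\le F_{t_2}$, and $\nu(\CS)\ge1-CN^{-c}$ by Lemma \ref{lem:mall}.

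Let $A$ be an antisymmetric operator on $E$ with $\|A\|\le1$, and put $u_\alpha=\chi\,Y_\alpha\Psi\cdot\Sigma^{-1}A\Psi$. Then $\sum_\alpha u_\alpha Y_\alpha\Psi=\chi A\Psi$. Also $|\sum_\alpha Y_\alpha u_\alpha|\le(N/\rho)^C$, by the bounds above. Integration by parts on $\so^n$ gives, for smooth $g$,
\begin{equation}\label{eq:ibp}
\Big|\int Av\cdot\nabla g\dd\nu\Big|\le(N/\rho)^C\|g\|_\infty .
\end{equation}

The Laplacian of $\CS$ is $(3N)^{-1}\sum_A(Av\cdot\nabla)^2$, where $A$ runs over the generators of the rotations in the coordinate planes of an orthonormal basis of $E$. Apply \eqref{eq:ibp} to the functions $Av\cdot\nabla K_sg$, and use (K3). With a larger $C$,
\[
\Big|\int(K_\tau g-g)\dd\nu\Big|\le\int_0^\tau\Big|\int\Delta K_sg\dd\nu\Big|\dd s\le(N/\rho)^C\sqrt\tau\,\|g\|_\infty .
\]
For $\tau=2\tau_0$ the factor $(N/\rho)^C\sqrt\tau$ is smaller than $1/N$. This proves the proposition.\qed

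\section{Proof of the main theorem}\label{sec:proof}
Part (ii) was proved in Section \ref{sec:weights}. We prove part (i) in three steps. We first pass to a bounded density, then estimate the remainder of Proposition \ref{prop:EP}, and finally integrate the entropy inequality.

Since $d_N$ is non-increasing, it suffices to consider $t=(1+\eps_0)t_*\le6\log N$, with $\eps_0>0$ small. Write $p=p_*$ and $\lambda=\lambda(p_*)$. Fix $0<\eps<\min(c_0/4,\eps_0/10)$ and $k\ge24/\eps$, and let $m$, $\Phi$ and $\CR_\tau$ be as in Proposition \ref{prop:EP}. Set
\[
\Xi(s)=N^pe^{-(\lambda-\eps)s}.
\]
Note that $\Xi(t_1)\ge N$, because $p-2.7\lambda>1$.

\medskip
\textbf{Step 1: a bounded density.}
Let $f=K_{\tau_0}F_{t_1}$ and $\Lambda=N^{1-c_0}$. By Proposition \ref{prop:first},
\[
\int_{\{f>e^\Lambda/2\}}f\dd\pi\le\frac{H(f)+1}{\Lambda-1}\le CN^{-c_0}.
\]
Let $g$ be $f\one\{f\le e^\Lambda/2\}$, normalized to a probability density. Then
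\begin{equation}\label{eq:g}
g\le\min(2f,e^\Lambda),\qquad\|g-f\|_\TV\le CN^{-c_0},\qquad\int\sum_i|v_i|^{2p}g\dd\pi\le C\,\Xi(t_1).
\end{equation}
The last bound is \eqref{eq:mom}, applied to $f=P_{t_1}K_{\tau_0}F_0$. For $s\ge t_1$ put $g_s=P_{s-t_1}g$, so that $g_s\le e^\Lambda$.

\medskip
\textbf{Step 2: the remainder.}
We show that, uniformly in $\tau\in[\tau_0,6]$ and $s\ge t_1$,
\begin{equation}\label{eq:rem}
\CR_\tau(g_s)\le Cm^{3p}\,\Xi(s)+CN^{-10}.
\end{equation}
Let $V$ have density $K_\tau g$, and put $S=\nabla\log K_\tau g(V)$. Define $z=m^{-1/4}V$ and $z'=(m^3\tau)^{1/2}S$. By Proposition \ref{prop:rep} and the convexity of $y\mapsto\Phi(|y|^2)$,
\[
\CR_\tau(g_s)\le\E\sum_i\Phi\big(|(R_{s-t_1}z)_i|^2\big)+\E\sum_i\Phi\big(|(R_{s-t_1}z')_i|^2\big).
\]
We apply Lemma \ref{lem:tail} to both terms, conditionally on $V$. By \eqref{eq:Phi}, Lemma \ref{lem:heat}, Jensen's inequality and \eqref{eq:g},
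\[
\E\sum_i\big[\Phi(|z_i|^2)+\Phi(|z_i'|^2)\big]\le Cm^{3p}\,\Xi(t_1).
\]
It remains to bound the mean energies. For $z$ we have $\theta=3/\sqrt m$. For $z'$, (K3) gives
\[
\theta'=\frac{m^3\tau|S|^2}N\le\frac{m^3}N\big(\Lambda-\log K_\tau g(V)\big).
\]
Since $\PP(K_\tau g(V)<e^{-u})\le e^{-u}$ for $u>0$, we get $\E(\theta')^k\le C(m^3\Lambda/N)^k\le Cm^{-k}$. Hence
\[
N\,\E[\Phi(\theta)+\Phi(\theta')]\le CNm^{-k/2}\le CN^{-10},
\]
and \eqref{eq:rem} follows.

\medskip
\textbf{Step 3: conclusion of the proof.}
Let $\mathsf h(s)=H(K_{\tau_0}g_s)$. Then $\mathsf h(t_1)\le\Lambda\le\Xi(t_1)$. On $[t_1,t]$ we have $\Xi\ge N^{-10}$. So \eqref{eq:DJ}, Proposition \ref{prop:EP} and \eqref{eq:rem} give
\[
\mathsf h'(s)\le-\frac9{20}\mathsf h(s)+Cm^{10}\,\Xi(s).
\]
Since $\frac9{20}>\sqrt2-1=\lambda$, we obtain $\mathsf h(t)\le Cm^{10}\Xi(t)$. Now $\lambda t_*=p\log N$, and therefore
\[
\mathsf h(t)\le CN^{16\eps-p\eps_0}\le CN^{-c}.
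\]
By \eqref{eq:g}, $\|K_{2\tau_0}F_t-K_{\tau_0}g_t\|_\TV\le CN^{-c_0}$. Proposition \ref{prop:desm} and Pinsker's inequality finally give
\[
\|F_t-\pi\|_\TV\le\|F_t-K_{2\tau_0}F_t\|_\TV+CN^{-c_0}+\sqrt{\mathsf h(t)/2}\le CN^{-c}.
\]
All the constants are independent of the initial state. This proves Theorem \ref{thm:main}.\qed

\appendix
\section{The heat semigroup on the sphere}\label{app}
The sphere $\CS$ has dimension $3N-4$ and constant Ricci curvature $(3N-5)/(3N)$, which is at least $1/2$ for $N\ge4$. We use the following facts. For (K1)--(K3) see \cite[Chapters 4 and 5]{BGL}; the second bound in (K3) is due to Hamilton \cite{Hamilton}.
\begin{itemize}
\item[(K1)] For a probability density $f$, $\frac{\mathrm d}{\mathrm d\tau}H(K_\tau f)=-I(K_\tau f)$ and $H(K_\tau f)\le e^{-\tau}H(f)$.
\item[(K2)] If $f$ and $g$ are positive solutions of the heat equation, then
\[
\frac{\mathrm d}{\mathrm d\tau}\int f\log\frac fg\dd\pi=-\int f\Big|\nabla\log\frac fg\Big|^2\dd\pi .
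\]
\item[(K3)] For bounded $g$, $\|\nabla K_\tau g\|_\infty\le\|g\|_\infty/\sqrt{2\tau}$. If $g$ is a bounded probability density, then
\[
\tau|\nabla\log K_\tau g|^2\le\log\big(\|g\|_\infty/K_\tau g\big).
\]
\item[(K4)] For $q\ge1$, $\int|\nabla_y\log h_\tau(x,y)|^{2q}h_\tau(x,y)\dd\pi(y)\le C_q(N/\tau)^q$.
\end{itemize}
To obtain (K4), use Bismut's formula \cite{Bismut,EL}. On a sphere, it expresses $\nabla_x\log h_\tau(x,y)$ as the conditional expectation, given the endpoint $y$ of the Brownian path, of a centred Gaussian vector with covariance at most $(2\tau)^{-1}\mathrm{Id}$. The kernel depends only on the distance between $x$ and $y$, so its gradients in $x$ and in $y$ have the same norm. Jensen's inequality then gives (K4).

\begin{thebibliography}{99}
\bibitem{BGL} Bakry, D.; Gentil, I.; Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.
\bibitem{BLM} Bassetti, F.; Ladelli, L.; Matthes, D. (2013). Infinite energy solutions to inelastic homogeneous Boltzmann equation. arXiv preprint; published in \emph{Electron. J. Probab.} \textbf{20} (2015).
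\bibitem{Biggins} Biggins, J. D. (1976). The first- and last-birth problems for a multitype age-dependent branching process. \emph{Adv. Appl. Probab.} \textbf{8} 446--459.
\bibitem{Bismut} Bismut, J.-M. (1984). \emph{Large Deviations and the Malliavin Calculus}. Birkh\"auser.
\bibitem{Bobylev} Bobylev, A. V. (1988). The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules. \emph{Sov. Sci. Rev. C Math. Phys.} \textbf{7} 111--233.
\bibitem{Caputo} Caputo, P. (2008). On the spectral gap of the Kac walk and other binary collision processes. \emph{ALEA} \textbf{4} 205--222. \texttt{arXiv:0807.3415}
\bibitem{CQS} Caputo, P.; Quattropani, M.; Sau, F. (2025). A universal cutoff phenomenon for mean-field exchange models. \texttt{arXiv:2506.12816}
\bibitem{CCL} Carlen, E. A.; Carvalho, M. C.; Loss, M. (2003). Determination of the spectral gap for Kac's master equation and related stochastic evolution. \emph{Acta Math.} \textbf{191} 1--54.
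\bibitem{CGL} Carlen, E. A.; Geronimo, J. S.; Loss, M. (2008). Determination of the spectral gap in the Kac model for physical momentum and energy-conserving collisions. \emph{SIAM J. Math. Anal.} \textbf{40} 327--364.
\bibitem{DR} Dolera, E.; Regazzini, E. (2014). Proof of a McKean conjecture on the rate of convergence of Boltzmann-equation solutions. \emph{Probab. Theory Related Fields} \textbf{160} 315--389.
\bibitem{Einav} Einav, A. (2011). On Villani's conjecture concerning entropy production for the Kac master equation. \emph{Kinet. Relat. Models} \textbf{4} 479--497.
\bibitem{EL} Elworthy, K. D.; Li, X.-M. (1994). Formulae for the derivatives of heat semigroups. \emph{J. Funct. Anal.} \textbf{125} 252--286.
\bibitem{Hamilton} Hamilton, R. S. (1993). A matrix Harnack estimate for the heat equation. \emph{Comm. Anal. Geom.} \textbf{1} 113--126.
\bibitem{Hauray} Hauray, M. (2016). Uniform contractivity in Wasserstein metric for the original 1D Kac's model. \emph{J. Stat. Phys.} \textbf{162} 1566--1570.
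\bibitem{JM} Jain, V.; Mizgerd, C. (2026). Total variation cutoff for Kac's walk on the sphere. \texttt{arXiv:2607.13401}
\bibitem{Janvresse} Janvresse, E. (2001). Spectral gap for Kac's model of Boltzmann equation. \emph{Ann. Probab.} \textbf{29} 288--304.
\bibitem{Kac} Kac, M. (1956). Foundations of kinetic theory. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol. III, 171--197.
\bibitem{McKean} McKean Jr, H. P. (1966). Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas. \emph{Arch. Rational Mech. Anal.} \textbf{21} 343--367.
\bibitem{MM} Mischler, S.; Mouhot, C. (2013). Kac's program in kinetic theory. \emph{Invent. Math.} \textbf{193} 1--147.
\bibitem{PS17} Pillai, N. S.; Smith, A. (2017). Kac's walk on $n$-sphere mixes in $n\log n$ steps. \emph{Ann. Appl. Probab.} \textbf{27} 631--650.
\bibitem{PS26} Pillai, N. S.; Smith, A. (2026). Kac's walk on rotation matrices mixes in $n^2\log n$ steps. \texttt{arXiv:2604.23828}
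\bibitem{Rousset} Rousset, M. (2014). A $N$-uniform quantitative Tanaka's theorem for the conservative Kac's $N$-particle system with Maxwell molecules. \texttt{arXiv:1407.1965}
\bibitem{Smith} Smith, A. (2014). A Gibbs sampler on the $n$-simplex. \emph{Ann. Appl. Probab.} \textbf{24} 114--130.
\bibitem{Tanaka} Tanaka, H. (1978). Probabilistic treatment of the Boltzmann equation of Maxwellian molecules. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{46} 67--105.
\bibitem{TV} Toscani, G.; Villani, C. (1999). Sharp entropy dissipation bounds and explicit rate of trend to equilibrium for the spatially homogeneous Boltzmann equation. \emph{Comm. Math. Phys.} \textbf{203} 667--706.
\bibitem{Villani98} Villani, C. (1998). Fisher information estimates for Boltzmann's collision operator. \emph{J. Math. Pures Appl.} \textbf{77} 821--837.
\bibitem{Villani03} Villani, C. (2003). Cercignani's conjecture is sometimes true and always almost true. \emph{Comm. Math. Phys.} \textbf{234} 455--490.
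\end{thebibliography}
\end{document}
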